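\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\G}{\Gamma}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\F}{\mathcal{F}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}

\title{Prescribed concentration in arbitrary domains for a singularly perturbed Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\sc abstract}. Let $\Om\subseteq\R^N$, $N\ge2$, be any smooth bounded domain and let $p$ be subcritical. We prove that every finite measure on $\overline\Om$ is the limit, at any prescribed scale $\e^{N-k}$ with $1\le k<N$, of the energy densities of positive solutions of $-\e^2\Delta u+u=u^p$ with Neumann conditions. The solutions exist for all small $\e$, and they tend to zero outside the support of the measure and countably many segments. In particular, every domain carries solutions with $k$-dimensional concentration sets for each $k\in\{1,\dots,N-1\}$, as conjectured by Ni. No minimality, non-degeneracy or non-resonance condition is needed.

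\begin{center}
{\it Key Words:} Singular Perturbations, Concentration Sets, Balanced Networks, Finite-dimensional Reduction.

\medskip
{\bf AMS subject classification: 35B25, 35J61, 35B40, 52C25}
\end{center}

\section{Introduction}

This paper is about the sets, and the measures, on which solutions of
\begin{equation}\tag{$P_\e$}\label{P}
\begin{cases}
-\e^2\Delta u+u=u^p&\text{in }\Om,\\
\frac{\pa u}{\pa\nu}=0&\text{on }\pa\Om,\\
u>0&\text{in }\Om
\end{cases}
\end{equation}
can concentrate as $\e\to0$. Here $\Om\subseteq\R^N$, $N\ge2$, is open, smooth, bounded and connected, and $\nu$ is the inner unit normal. We set $p^*=\frac{N+2}{N-2}$, with $p^*=\infty$ if $N=2$. We show that for $1<p<p^*$ the limit distribution of the energy can be prescribed freely, whatever the domain.

Problem \eqref{P} describes steady states in models of chemotaxis and of biological pattern formation, see \cite{lnt,ni1}. Its best known solutions are {\em spikes}, modelled on the positive radial solution $w$ of
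\begin{equation}\label{w}
-\Delta w+w=w^p\quad\text{in }\R^N,\qquad w\in H^1(\R^N).
\end{equation}
Least energy solutions have a single spike, on the boundary \cite{nt1,nt2}. Solutions with any fixed number of interior spikes were found in \cite{gw}. Their number was allowed to be of order $(\e|\log\e|)^{-N}$ in \cite{lnw}, and of order $\e^{-N}$ in \cite{awz}. In these three papers the spikes are located by a maximization related to sphere packing, and their distribution is not prescribed.

Ni \cite{ni1,ni2} conjectured that for every integer $0\le k\le N-1$, and for $p$ in a suitable interval $(1,p_k)$, problem \eqref{P} has a solution with a $k$-dimensional concentration set whenever $\e$ is small. The main progress has come from {\em layers}, whose profile across the limit set is the ground state of $\R^{N-k}$ and whose energy is of order $\e^{N-k}$. Malchiodi and Montenegro \cite{mm1,mm2} constructed layers along $\pa\Om$, and Malchiodi \cite{mal} along non-degenerate closed geodesics of $\pa\Om$ for $N=3$. Mahmoudi and Malchiodi \cite{mama} treated non-degenerate minimal submanifolds of $\pa\Om$ of any dimension, for $p<\frac{N-k+2}{N-k-2}$. See also \cite{wy} for interior segments and \cite{dmm} for the limiting exponent.

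These results have two limitations. Because of resonances, they do not cover all small values of $\e$. Moreover, for $k\le N-2$ they require a smooth non-degenerate minimal submanifold, which a given domain need not have. Ao, Musso and Wei \cite{amw1,amw2} observed that chains of spikes do not resonate, and obtained concentration on suitable segments and triple junctions of planar domains. See also \cite{acw} for boundary arcs. Those limit sets are one-dimensional and still subject to geometric assumptions.

We say that a family of solutions $(u_\e)$ has {\em concentration set} $S$ if $S$ is compact, $u_\e\to0$ locally uniformly in $\overline\Om\setminus S$, and $\{u_\e\ge1\}\to S$ in the Hausdorff distance. Our main result is the following.

\begin{thm}\label{main}
Let $\Om\subseteq\R^N$, $N\ge2$, be a smooth bounded domain, let $1<p<p^*$, and let $K\subseteq\overline\Om$ be any non-empty compact set. There is a compact set $S\subseteq\overline\Om$, the union of $K$ and of countably many segments, all but finitely many of which lie in any given neighborhood of $K$, with the following property.

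For every real $k\in[1,N)$ and every finite positive Borel measure $\mu$ supported in $K$ there is $\e_0>0$ such that \eqref{P} has a solution $u_\e$ for {\em every} $\e\in(0,\e_0)$, and as $\e\to0$:
\begin{itemize}
\item[(i)] $\e^{k-N}u_\e^{p+1}\,dx\rightharpoonup\mu$ and $\e^{k-N}(\e^2|\n u_\e|^2+u_\e^2)\,dx\rightharpoonup\mu$ as measures on $\overline\Om$;
\item[(ii)] $(u_\e)$ is uniformly bounded and has concentration set $S$.
\end{itemize}
If $K$ is a simplex contained in $\Om$, finitely many segments suffice.
\end{thm}

Taking for $\mu$ the volume measure of a submanifold, we obtain Ni's conjecture in every domain, with $p_k=p^*$. The case $k=0$ is contained in \cite{nt1}.

\begin{cor}\label{cor}
Let $\Om$ and $p$ be as above, let $k\in\{1,\dots,N-1\}$, and let $K\subseteq\overline\Om$ be any compact $k$-dimensional submanifold, with or without boundary. Then for all small $\e$ there are solutions of \eqref{P} such that $\e^{k-N}u_\e^{p+1}dx\rightharpoonup\mathcal H^k|_K$, and whose concentration set contains $K$ and has Hausdorff dimension $k$.
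\end{cor}

Neither the bound on $p$ nor the presence of $S\setminus K$ can be removed from Theorem \ref{main}.

\begin{pro}\label{sharp}
Let $u_\e$ solve \eqref{P} along a sequence $\e\to0$.

{\rm(a)} If $u_\e^{p+1}dx/\int_\Om u_\e^{p+1}$ converges to a measure with compact support in $\Om$, then $p\le p^*$. If in addition $(u_\e)$ is uniformly bounded, then $p<p^*$.

{\rm(b)} For every $M$ there is $\theta=\theta(N,p,M)>0$ with the following property. If $u_\e\le M$, $B_R(x_0)\subseteq\Om$, and $(u_\e)$ has concentration set $S\subseteq B_{\theta R}(x_0)$, then $S$ is invariant under all rotations about some point.
\end{pro}

\begin{rems}
(a) The submanifold in Corollary \ref{cor} need not be minimal, and it may lie in $\Om$ or in $\pa\Om$. Choosing a fractal $K$ in Theorem \ref{main} gives concentration sets of every real dimension in $[1,N)$.

(b) Our solutions have the same order of energy as layers, but they are made of about $\e^{-k}$ separated spikes. We do not claim that the layers of \cite{mama} persist at resonant values of $\e$, and we prove no existence result for $p\ge p^*$.
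\end{rems}

Let us describe the proof. Interior spikes repel each other and are repelled by the boundary, with a force that decays exponentially with the distance. A straight chain of equidistant spikes is in equilibrium if its ends are held, so it behaves like a compressed bar. We use spacings close to $\e|\log\e|^2$. Adding one spike to a chain then changes its force only by a factor $1+O(\e|\log\e|^4)$. Hence the force in each chain can be prescribed very accurately for every $\e$, and this is why no value of $\e$ is excluded.

A dense cluster of spikes near $K$ tends to expand, and has to be held by a network of chains leaning on $\pa\Om$. The main difficulty is to find such a network in an arbitrary domain. It must meet three requirements.

{\bf 1) Balance and non-degeneracy.} A vector field which shortens no segment of $\Om$, and which moves no point near $\pa\Om$ closer to it, is an infinitesimal symmetry of $\Om$. By compactness, finitely many of these constraints already have the same effect. Linear duality then gives a balanced network with positive forces, non-degenerate up to symmetries.

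{\bf 2) Angles.} Chains leaving a common spike must form angles larger than $60^\circ$, otherwise their first spikes interact too strongly. We split every edge into many thin strands, and replace every junction with a small Voronoi diagram having only large angles.

{\bf 3) Capacity.} The network contains only $o(\e^{-1})$ spikes. Near prescribed points we stretch many weaker chains between its edges, then still weaker chains between these, and so on. After $N-1$ steps there is room for $\e^{-k}$ spikes, for any $k<N$.

Several ingredients come from earlier work. Balanced networks of spikes were used in \cite{mal2,amw2,ampw}, in analogy with Kapouleas' construction of constant mean curvature surfaces \cite{kap}. The reduction with many spikes follows \cite{lnw,awz}; we prove the version we need. The duality between rigidity and positive stresses is that of Roth and Whiteley \cite{rw}, and our non-degeneracy is a form of prestress stability \cite{cw}. The diagrams in 2) are Maxwell's reciprocal figures \cite{max}, built with the refinement method of Chew \cite{chew} and with Ruppert's treatment of sharp corners \cite{rup}. What is new is the construction of a suitable network in every domain, and its use as a support for arbitrary distributions of spikes.

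Section \ref{s:geo} contains the geometric construction. In Section \ref{s:red} we reduce \eqref{P} to a balance of forces, which we solve in Section \ref{s:bal}. Theorem \ref{main} and Proposition \ref{sharp} are proved in Section \ref{s:app}.

\begin{center}{\bf Notation and conventions}\end{center}

\noindent- We write $d(x)=\mathrm{dist}(x,\pa\Om)$ and $\mathcal C=\{x\in\Om:d(x)<d_0\}$. The number $d_0>0$ is so small that $d$ and the nearest point projection $\pi$ onto $\pa\Om$ are smooth on $\overline{\mathcal C}$, with $d_0|\n^2d|\le\frac12$.

\noindent- $\kg$ is the space of the fields $Y(x)=Ax+b$, with $A$ skew-symmetric, which are tangent to $\pa\Om$. Their flows preserve $\Om$ and $d$. If $\Om$ has no continuous symmetry, $\kg=\{0\}$.

\noindent- We set $\Om_\e=\frac1\e\Om$ and $L=|\log\e|^2$. Every fixed power of $\e$ or of $L$ is $e^{o(L)}$.

\noindent- The positive constants $c,C$ do not depend on $\e$ and may change from line to line.

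\section{Geometric constructions}\label{s:geo}

In this section we build the network along which the strongest chains will be placed. Neither $\e$ nor $p$ appears here.

\subsection{Frames, nets and boxes}

A {\em frame} $\G$ consists of a finite set of vertices $V\subseteq\Om$, not contained in a hyperplane, and of a finite set of edges. An edge is either a {\em bar} $[a,b]\subseteq\Om$ with $a\ne b$ in $V$, or a {\em leg} $[a,\pi(a)]$ with $a\in V\cap\mathcal C$. The union of the edges is denoted by $|\G|$. The frame is {\em embedded} if distinct edges meet only at common endpoints.

The length $\ell_e$ of an edge, equal to $|a-b|$ or to $d(a)$, is a smooth function of the positions of the vertices. We write $\n\ell_e\in(\R^N)^V$ for its gradient. The component $\n_a\ell_e$ at an endpoint $a$ is minus the direction in which $e$ leaves $a$. Restriction to $V$ identifies $\kg$ with a subspace of $(\R^N)^V$. A vector $X\in(\R^N)^V$ is a {\em flex} if $\n\ell_e\cdot X=0$ for all $e$. The elements of $\kg$ are flexes.

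\begin{df}
A {\em net} is a frame together with forces $f_e>0$ such that $\sum_ef_e\n\ell_e=0$. It is {\em non-degenerate} if $H=\sum_ef_e\n^2\ell_e$ satisfies $HX\cdot X>0$ for every flex $X\notin\kg$.
\end{df}

For $Y\in\kg$, the identity $\n\ell_e\cdot Y=0$ holds for all positions of the vertices. Differentiating it and summing, we find $HY=0$ for every net.

\begin{df}\label{box}
Given a compact interval $I\subseteq(0,1)$ of positive length, let
\[
D_1=I\times\{0,1\}^{N-1},\qquad D_j=I^{j-1}\times[0,1]\times\{0,1\}^{N-j}\quad(2\le j\le N).
\]
A {\em box} of an embedded net $\G$ is a bi-Lipschitz embedding $\Phi:I\times[0,1]^{N-1}\to\Om$, affine in each variable, such that:
\begin{itemize}
\item[(a)] the angle between $\pa_i\Phi$ and $\pa_j\Phi$ lies in $[80^\circ,100^\circ]$ for $i\ne j$;
\item[(b)] each of the segments forming $\Phi(D_1)$ lies in the interior of a bar, and $\Phi(D_2\cup\dots\cup D_N)\cap|\G|=\Phi(D_1)$.
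\end{itemize}
\end{df}

The goal of the section is the next result.

\begin{pro}\label{net}
For every non-empty compact $K\subseteq\overline\Om$ there is a set $S$, of the form described in Theorem \ref{main}, with the following property. For all $\delta>0$ and $x_1,\dots,x_M\in K$ there is an embedded non-degenerate net $\G$ such that:
\begin{itemize}
\item[(a)] any two edges with a common vertex form an angle larger than $60^\circ$;
\item[(b)] the Hausdorff distance between $|\G|$ and $S$ is less than $\delta$;
\item[(c)] $\G$ has boxes $\Phi_1,\dots,\Phi_M$ with disjoint images, the image of $\Phi_\beta$ lying in $B_\delta(x_\beta)$.
\end{itemize}
\end{pro}

\subsection{Rigid frames}

A finite set $F\subseteq\Om$ {\em surrounds} a point $x\in\Om$ if there is a family of edges at $x$ whose directions positively span $\R^N$, and which consists of bars from $x$ to points of $F$ and possibly of the leg at $x$. This is an open condition on $x$. If $X$ satisfies $\n\ell_e\cdot X\ge0$ for the edges of this family, then
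\begin{equation}\label{sur}
|X(x)|\le C(x)\max_F|X|.
\end{equation}
To {\em attach} $x$ to $F$ means to add $x$ and these edges to a frame whose vertices include $F$.

A frame is {\em rigid} if the edge directions at each vertex positively span $\R^N$, and if every $X$ with $\n\ell_e\cdot X\ge0$ for all $e$ belongs to $\kg$. Rigidity is preserved by adding edges and, by \eqref{sur}, by attaching points.

\begin{lem}\label{local}
Let $x_0\in\overline\Om$ and $r>0$. There are a finite set $F\subseteq\Om\cap B_r(x_0)$ and an open neighborhood $O\subseteq B_r(x_0)$ of $x_0$ such that $F$ surrounds every point of $O\cap\Om$, by edges contained in $B_{2r}(x_0)$.
\end{lem}

\begin{proof}
If $x_0\in\Om$, take the vertices of a small $N$-simplex around $x_0$. If $x_0\in\pa\Om$, let $\tau_1,\dots,\tau_{N-1}$ be an orthonormal tangent basis and take the points $x_0+r'(\nu\pm\tau_i)$, with $r'$ small. For $x\in\Om$ close to $x_0$, the signed distance from $\pa\Om$ increases along the segments from $x$ to these points, so the segments lie in $\Om$. Their directions and that of the leg are close to those of $\nu\pm\tau_i$ and $-\nu$, which positively span $\R^N$.
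\end{proof}

\begin{lem}\label{liou}
Let $X:\Om\to\R^N$ be any map such that $(X(x)-X(y))\cdot(x-y)\ge0$ whenever $[x,y]\subseteq\Om$, and $X\cdot\n d\ge0$ in $\mathcal C$. Then $X\in\kg$.
\end{lem}

\begin{proof}
The map $X$ is monotone on every ball of $\Om$. Hence it is locally bounded and continuous almost everywhere, see \cite{aa}. Its mollifications are locally monotone, so the symmetric part of $DX$ is a measure with values in the non-negative matrices.

Let $0<t<d_0$, and let $\chi$ be smooth, non-decreasing, zero near $0$ and equal to $1$ on $[t,\infty)$. Then
\[
0\le\langle\operatorname{div}X,\chi(d)\rangle=-\int_\Om\chi'(d)\,X\cdot\n d\le0 .
\]
Since $t$ is arbitrary, the symmetric part of $DX$ vanishes. As $\Om$ is connected, $X$ agrees almost everywhere with a field $Y=Ax+b$, with $A$ skew-symmetric. For each $x$ we have $(X-Y)(x)\cdot(x-y)\ge0$ for almost all $y$ near $x$, so $X=Y$ everywhere. The vanishing of the above integrals now gives $Y\cdot\n d=0$ in $\mathcal C$. Thus $Y\in\kg$.
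\end{proof}

\begin{lem}\label{rigid}
There is a rigid frame $\G_0$ whose vertices surround every point of $\Om$.
\end{lem}

\begin{proof}
By Lemma \ref{local} and the compactness of $\overline\Om$, some finite set $F_0$, not contained in a hyperplane, surrounds every point of $\Om$. Let $C(x)$ be the corresponding constants in \eqref{sur}. Consider the set $\mathcal K$ of all maps $X:\Om\to\R^N$ such that
\[
|X(x)|\le C(x)\ \text{ for all }x,\qquad X|_{F_0}\perp\kg|_{F_0},\qquad\max_{F_0}|X|=1 .
\]
It is compact in the product topology. Every possible bar or leg $e$ defines a closed condition $\n\ell_e\cdot X\ge0$. By Lemma \ref{liou}, no element of $\mathcal K$ satisfies all these conditions. So there is a finite set of edges whose conditions are not simultaneously satisfied in $\mathcal K$.

Form a frame with these edges, taking as $V$ the union of $F_0$ and of their endpoints in $\Om$. Then attach every point of $V$ to $F_0$. Let $X\in(\R^N)^V$ satisfy $\n\ell_e\cdot X\ge0$ for all edges. Subtracting an element of $\kg$, we may assume $X|_{F_0}\perp\kg|_{F_0}$. If $X|_{F_0}\ne0$, then by \eqref{sur} a positive multiple of $X$, extended by zero, belongs to $\mathcal K$. This is impossible. Hence $X|_{F_0}=0$, and $X=0$ by \eqref{sur}.
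\end{proof}

\begin{lem}\label{setS}
There is a set $S$, of the form described in Theorem \ref{main}, such that for every $\delta>0$ some rigid frame is within Hausdorff distance $\delta$ of $S$ and has a vertex within distance $\delta$ of each point of $K$.
\end{lem}

\begin{proof}
Let $F_0$ be as above and $O_0=\R^N$. For $j\ge1$, apply Lemma \ref{local} at the points of $K$ with a radius $r_j\le2^{-j}$, and extract a finite cover of $K$. Let $O_j$ and $F_j$ be the unions of the corresponding sets $O$ and $F$. We take $r_j$ so small that $F_j\subseteq O_{j-1}$. Define $\G_j$ from $\G_{j-1}$ by attaching each point of $F_j$ to $F_{j-1}$. These frames are rigid, and the edges added at step $j+1$ lie within $2r_j$ of $K$. Every point of $K$ is within $2r_j$ of $F_j$. So $S=K\cup\bigcup_j|\G_j|$ has the required properties.

Suppose now that $K\subseteq\Om$ is a simplex with vertices $a_i$. Attach the $a_i$ to $F_0$, and let $S$ be the union of $K$ and of the resulting frame. Let $\xi_0,\dots,\xi_N$ be the vertices of a very small $N$-simplex around the origin. Attach the points $a_i+\xi_l$ by edges close to those used for $a_i$. The convex hull of these points lies in $\Om$, is close to $K$, and contains $K$ in its interior. We can therefore attach to them any finite subset of $K$, staying close to $S$.
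\end{proof}

\begin{lem}\label{embed}
For every rigid frame $\G$ there is an embedded non-degenerate net $\G'$ with $|\G'|=|\G|$, all of whose vertices have degree at least three.
\end{lem}

\begin{proof}
No $X$ satisfies all the inequalities $\n\ell_e\cdot X\ge0$ with one of them strict. By Stiemke's theorem of the alternative, there are $f_e>0$ with $\sum f_e\n\ell_e=0$.

Add as vertices the points where two non-collinear edges cross, and cut every edge at all the vertices lying on it. Each piece inherits the force of its edge. Pieces that coincide are identified, and their forces are added. The result $\G'$ is an embedded net with degrees at least three. Let $H'$ be its matrix $H$.

A flex $X$ of $\G'$ restricts to a flex of $\G$. Subtracting an element of $\kg$, we may assume that $X$ vanishes at the old vertices. Let $y_0,\dots,y_m$ be the consecutive vertices on an old edge $e$, starting from an endpoint $y_0\in V$. The differences $X(y_i)-X(y_{i-1})$ are orthogonal to $e$. Hence the contribution of $e$ to $H'X\cdot X$ is $f_e\Sigma_e$, where
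\[
\Sigma_e=\sum_{i=1}^m\frac{|X(y_i)-X(y_{i-1})|^2}{|y_i-y_{i-1}|},
\]
plus $f_e\n^2d(y_m)X(y_m)\cdot X(y_m)$ if $e$ is a leg. For a leg, $\Sigma_e\ge|X(y_m)|^2/d_0$ by the Cauchy--Schwarz inequality. In both cases the contribution is at least $\frac12f_e\Sigma_e$. So $H'X\cdot X>0$ unless $X=0$.
\end{proof}

\subsection{Opening the angles}

Let $\G$ be an embedded non-degenerate net. Suppose that each force is written as a sum of positive numbers, $f_e=\sum_sf_{e,s}$. We call the pairs $(e,s)$ {\em strands}.

A {\em model} at a vertex $a$ is a finite connected graph in $\R^N$, with nodes $y_{a,i}$ and with straight {\em inner edges} carrying positive forces, together with one half-line for each strand $(e,s)$ at $a$. This half-line starts at a node, has the direction in which $e$ leaves $a$, and carries the force $f_{e,s}$. We require that:
\begin{itemize}
\item inner edges and half-lines meet only at common endpoints;
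\item at each node the outgoing unit vectors, multiplied by the forces, add up to zero.
\end{itemize}
If the edges at $a$ are not split, a single node is a model.

For two strands of the same edge $e$, take the difference of the starting points of their half-lines and project it onto $e^\perp$. The result is not zero, because the half-lines do not overlap. We say that models at all the vertices are {\em compatible} if, for any two strands of a bar, the vectors obtained in this way at its two ends have non-negative scalar product.

\begin{lem}\label{blow}
Given compatible models, for small $\rho>0$ there is an embedded non-degenerate net $\G_\rho$ with vertices $a+o(1)+\rho(y_{a,i}+o(1))$, where the first $o(1)$ does not depend on $i$. Its edges are the inner edges of the models and the strands.
\end{lem}

Thus as $\rho\to0$ each strand converges to the edge it comes from, the inner edges shrink to the old vertices, and the angles converge to those of the models.

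\begin{proof}
Let $\ell_e^0$ be the lengths of the edges of $\G$, and set $h_e(t)=t+\frac\Lambda2(t-\ell_e^0)^2$. The function $\mathcal W=\sum f_eh_e(\ell_e)$ is critical at $\G$, with Hessian $H+\Lambda\sum f_e\n\ell_e\otimes\n\ell_e$. By non-degeneracy and compactness of the unit sphere, we can fix $\Lambda$ so large that this Hessian is non-negative with kernel $\kg$.

For points $x_{a,i}$ close to $a$, let $\ell_{e,s}$ be the lengths of the corresponding strands, and set
\[
\mathcal W_\rho=\sum_{e,s}f_{e,s}h_e(\ell_{e,s})+\frac1{2\rho}\sum_{\text{inner edges}}\omega_{a,ij}|x_{a,i}-x_{a,j}|^2 .
\]
Here $\omega_{a,ij}$ is the force of the inner edge divided by its length in the model.

{\em Balance.} Write $x_{a,i}=a+X_a+\rho(y_{a,i}+z_{a,i})$, with $X\in\kg^\perp$ and $\sum_iz_{a,i}=0$ for each $a$. The gradients $G_{a,i}=\n_{x_{a,i}}\mathcal W_\rho$ are smooth functions of $(\rho,X,z)$ up to $\rho=0$. They vanish at $(0,0,0)$ because the models are balanced. Consider the square system
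\[
G_{a,i}(\rho,X,z)=Y(a)\quad\text{for all }a,i,
\]
in the unknowns $X$, $z$ and $Y\in\kg$.

Its linearization at the origin, for $\rho=0$, is injective. Indeed, summing the linearized equations over $i$ gives $(\n^2\mathcal W\,X)_a=m_aY(a)$, where $m_a$ is the number of nodes at $a$. Multiplying by $Y$ we get $Y=0$, and then $X=0$. What remains says that $z_{a,\cdot}$ is in the kernel of a weighted Laplacian on a connected graph, so $z=0$.

The implicit function theorem gives a solution tending to zero with $\rho$. Since $\mathcal W_\rho$ is invariant under the flow of $Y$,
\[
0=\sum_{a,i}G_{a,i}\cdot Y(x_{a,i})=\sum_am_a|Y(a)|^2+o(1)|Y|^2 .
\]
Hence $Y=0$, and we have a critical point of $\mathcal W_\rho$. Each term of $\mathcal W_\rho$ is a function of the length of one edge, with positive derivative. Taking these derivatives as forces, we obtain a net $\G_\rho$.

{\em Non-degeneracy.} On flexes, the quadratic form $H$ of $\G_\rho$ coincides with $\n^2\mathcal W_\rho$. Suppose that, along a sequence $\rho\to0$, this Hessian is non-positive on some unit vector orthogonal to $\kg$. The first sum in $\mathcal W_\rho$ has bounded Hessian, so a limit of these vectors is constant on each model. It defines $X\in(\R^N)^V\setminus\kg$ with $\n^2\mathcal W\,X\cdot X\le0$, a contradiction.

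{\em Embeddedness.} Pieces converging to disjoint parts of $\G$ do not meet. Near $a$, translate by $a+X_a$ and dilate by $1/\rho$. The nodes and the directions of all the edges converge to those of the model. Since half-lines with different directions diverge linearly, new intersections could occur only between strands of the same edge $e$.

If $e$ is a leg, such strands have different endpoints on $\pa\Om$, because $d\pi$ is injective on $e^\perp$ and vanishes along $e$. So they are disjoint. If $e=[a,b]$ is a bar, parametrize two strands affinely on $[0,1]$. At a common point their parameters differ by $O(\rho)$. Project along $b+X_b-a-X_a$, divide by $\rho$ and let $\rho\to0$. We find that a convex combination of the two vectors in the definition of compatibility is zero, which is impossible.
\end{proof}

The models with large angles come from the next lemma. Given an integer $J$ and a small $\tau>0$, we subdivide a segment of length $f$ as follows. We make $J$ steps of length $\tau$ at each end, and divide the middle part into $\lfloor f/\tau-2J\rfloor$ equal steps. For small $\tau$ all the steps have length in $[\tau,1.1\tau]$. The subdivision is symmetric and depends only on $f$, $J$ and $\tau$.

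\begin{lem}\label{del}
Let $T$ be a triangle with $J\sin\vartheta\ge1$ for each of its angles $\vartheta$. Let $\tau$ be small, and let $P_0\subseteq\pa T$ be the set of the subdivision points of its sides, corners included. There is a finite set $P\subseteq T$ with $P\cap\pa T=P_0$ and with the following property. If three points of $P$ lie on the boundary of an open disc $D$ disjoint from $P$, then all the angles of the triangle they span are smaller than $120^\circ$.
\end{lem}

\begin{proof}
Starting from $P_0$, keep adding points of $T$ at distance at least $\tau$ from all the previous ones, as long as possible. Let $P$ be the resulting set. No added point lies on $\pa T$, and every point of $T$ is at distance less than $\tau$ from $P$.

{\em Close pairs.} Two points of $P$ at distance less than $\tau$ belong to $P_0$ and do not lie on a common side. Let $o$ be the corner between their sides, $\vartheta$ its angle, and $r,r'$ their distances from $o$. Their mutual distance is at least $\max\{r,r'\}\sin\vartheta$, so $r,r'<J\tau$, and both are multiples of $\tau$. It is also at least $|r-r'|$, so $r=r'$. Finally, $2r\sin\frac\vartheta2<\tau\le r$ gives $\vartheta<60^\circ$.

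{\em The open disc having a step as diameter contains no point of $P$.} Such a point would be at distance less than $1.1\tau/\sqrt2<\tau$ from an end of the step. The two points would form a close pair, so they would be equidistant from a corner $o$ of the side containing the step. But the disc lies strictly between the circles centered at $o$ through the two ends of the step.

{\em The center of $D$ lies in $T$.} Otherwise, join it to an interior point of the triangle spanned by the three points. This segment lies in $D$ and crosses $\pa T$ in the interior of a step. The line through the step separates the center from the interior of $T$. Since $D\cap P=\emptyset$, this line cuts $D$ along a chord contained in the step. The part of $\overline D$ strictly on the side of $T$ is then contained in the open disc having the step as diameter. One of the three points lies in this part, a contradiction.

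It follows that the radius of $D$ is less than $\tau$. Suppose that the triangle has an angle of at least $120^\circ$. Its smallest angle is at most $30^\circ$, so the opposite side is shorter than $\tau$ and joins a close pair. The large angle is at one point of this pair. At that point the short side divides the straight angle of $T$ into the angles $90^\circ\pm\frac\vartheta2$, both smaller than $120^\circ$. This is a contradiction.
\end{proof}

\begin{lem}\label{angles}
Let $\G$ be an embedded non-degenerate net with degrees at least three. By finitely many applications of Lemma \ref{blow}, with arbitrarily small parameters, $\G$ can be changed into a net all of whose angles are larger than $60^\circ$.
\end{lem}

\begin{proof}
{\em Step 1: reduction to degree three.} At a vertex of degree $m\ge4$, let $t_1,\dots,t_m$ be the outgoing directions and $f_1,\dots,f_m$ the forces. Number them so that $t_1,t_2$ form the smallest angle. Take the model with nodes $0$ and $y=f_1t_1+f_2t_2$, joined by an inner edge of force $|y|$. The first two half-lines start at $y$, and the others at $0$. This model is balanced. Apart from the origin, the inner edge and the first two half-lines lie in the open sector between $t_1$ and $t_2$, which contains no other $t_j$. So there are no unwanted intersections.

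Using single nodes at the other vertices, Lemma \ref{blow} replaces our vertex by two vertices of degrees $3$ and $m-1$. After finitely many steps all the degrees are equal to three.

{\em Step 2: Voronoi models.} At each vertex we now have $f_1t_1+f_2t_2+f_3t_3=0$, with distinct unit vectors $t_j$. They span a plane, in which there is a triangle $T$ with outer normals $t_j$ and side lengths $f_j$. Choose the same $J$ and $\tau$ for all these triangles. Split each force $f_e$ into the lengths of the steps of its subdivision.

As a model we take the Voronoi diagram, in the plane of $T$, of the set $P$ of Lemma \ref{del}. We recall its standard properties, see \cite[Chapters 7 and 9]{berg}. It is a connected embedded graph. Its nodes are the centers of the open discs disjoint from $P$ with at least three points of $P$ on the boundary. These points span a convex polygon, and the polygons tile $T$. The edges leaving a node correspond to the sides of its polygon: they lie on the perpendicular bisectors and point along the outer normals. The half-lines correspond to the sides lying on $\pa T$, that is, to the steps.

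Give each edge a force equal to the length of the corresponding side. Every node is then balanced, because its polygon is closed. The angle between consecutive edges at a node is $180^\circ$ minus an interior angle of the polygon. It exceeds $60^\circ$ by Lemma \ref{del}, applied to three consecutive vertices of the polygon.

It remains to match the strands at the two ends of a bar $e$. The bar corresponds to one side in each of two triangles, and both sides are orthogonal to $e$. Orient them so that their directions have non-negative scalar product, and match their steps in order. The forces agree, because the subdivision is symmetric. The models are compatible, because the half-lines lie on the bisectors of the steps. Lemma \ref{blow} concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{net}}

Take $S$ and a rigid frame from Lemma \ref{setS}, with $\delta/4$ in place of $\delta$. For each $\beta$, choose a vertex $a_\beta$ within $\delta/4$ of $x_\beta$, and two points $b_\beta\ne b'_\beta$ very close to $a_\beta$. These points can be attached to the neighbors of $a_\beta$ by edges close to the edges at $a_\beta$.

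For almost every choice of these pairs, each midpoint $o_\beta=\frac12(b_\beta+b'_\beta)$ avoids the frame, all the attaching edges, and the segments $[b_{\beta'},b'_{\beta'}]$ with $\beta'\ne\beta$. Indeed, each of these segments is a null set which is independent of at least one of $b_\beta,b'_\beta$.

Use orthonormal coordinates centered at $o_\beta$, with first axis along $b'_\beta-b_\beta$. Instead of $b_\beta$ and $b'_\beta$, attach the points $b_\beta+r(0,c)$ and $b'_\beta+r(0,c)$ for $c=(c_2,\dots,c_N)\in\{0,1\}^{N-1}$. For each $c$, join the two points by a bar. The frame is still rigid. Fix $r>0$ so small that the closed balls $\overline B_{4Nr}(o_\beta)$ are disjoint, lie in $\Om\cap B_\delta(x_\beta)$, and meet the frame only along these $2^{N-1}$ parallel bars.

Now apply Lemmas \ref{embed} and \ref{angles}. With small parameters we obtain a net $\G$ satisfying (a) and (b). In $B_{2Nr}(o_\beta)$ it consists of one non-empty bundle of disjoint segments for each $c$. We parametrize each of these segments by an affine map $\gamma(t)$ with first coordinate $rt$. This map is as close as we wish to $t\mapsto r(t,c)$.

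For each pair $c,c'$ differing only in the entry $c_2$, choose $\gamma_c$ and $\gamma_{c'}$ in the two bundles so that $|\gamma_c(\frac12)-\gamma_{c'}(\frac12)|$ is minimal. By minimality, the segment joining these two points meets no other edge of $\G$. The same is then true of $[\gamma_c(t),\gamma_{c'}(t)]$ for $t$ in a short interval $I$ around $\frac12$. Let $\Phi_\beta$ be the map, affine in each variable, such that $\Phi_\beta(t,c)=\gamma_c(t)$ for all $c$.

The map $r^{-1}\Phi_\beta$ is $C^1$-close to the identity. So $\Phi_\beta$ is bi-Lipschitz and satisfies (a) of Definition \ref{box}. We have just checked condition (b) on $D_2$. On $D_j$ with $j\ge3$ the second coordinate is close to $\frac12$, so $\Phi_\beta(D_j)$ stays away from all the bundles. Hence $\Phi_\beta$ is a box. \qed

\section{Approximate solutions and reduction}\label{s:red}

After a dilation, \eqref{P} becomes
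\begin{equation}\tag{$\tilde P_\e$}\label{tP}
-\Delta u+u=u^p,\quad u>0\quad\text{in }\Om_\e,\qquad\pa_\nu u=0\quad\text{on }\pa\Om_\e .
\end{equation}
In this section we solve \eqref{tP} near a sum of spikes up to Lagrange multipliers, and we compute the multipliers.

\subsection{The interaction of spikes}

For $1<p<p^*$, equation \eqref{w} has a unique positive radial solution. It is decreasing and satisfies $w+|\n w|\le Ce^{-|x|}$ and $|\n w|\le Cw$. Every bounded solution of $-\Delta\phi+\phi=pw^{p-1}\phi$ is a linear combination of the $\pa_lw$. See \cite{gnn,kw,nt2}.

Let $G$ be the fundamental solution of $1-\Delta$. Let $\mathcal I$ be the entire radial solution of $\Delta\mathcal I=\mathcal I$ with $\mathcal I(0)=1$; it is comparable to $(1+r)^{-\frac{N-1}2}e^r$. The mean of a solution of $\Delta h=h$ over the boundary of a ball of radius $r$ is $\mathcal I(r)$ times its value at the center. Set $g=(\int\mathcal Iw^p)\,G$. From $w=G*w^p$ we get
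\[
w(r)-g(r)=\int_{|y|>r}\big(\mathcal I(r)G(y)-G(r)\mathcal I(y)\big)w^p(y)\,dy,
\]
and therefore
\begin{equation}\label{wg}
|w-g|+|w'-g'|\le Cr^Ce^{-pr}\qquad\text{for }r\ge1 .
\end{equation}
The force between two spikes will be given by
\[
\Psi(r)=-g'(r),\qquad\Theta(q)=-\n g(q)=\Psi(|q|)\frac q{|q|}.
\]
For large $r$, the functions $\Psi$, $-\Psi'$ and $\Psi''$ are comparable to $r^{-\frac{N-1}2}e^{-r}$.

Fix a constant $C_0$. Given points $Q_1,\dots,Q_n\in\Om_\e$, let $d_i=\mathrm{dist}(Q_i,\pa\Om_\e)$. The configuration is {\em admissible} if:
\begin{itemize}
\item $|Q_i-Q_j|\ge L-L^{2/3}$ for $i\ne j$;
\item $d_i\ge L$, except for at most $C_0$ points, called {\em feet}, which satisfy $|2d_i-L|\le C_0$ and are at mutual distance at least $4L$.
\end{itemize}
Notice that $n\le C\e^{-N}=e^{o(L)}$. We write $w_i=w(\cdot-Q_i)$, and we let $\Om_i$ be the set of the points of $\Om_\e$ for which $Q_i$ is a nearest point of the configuration. Fix a non-zero smooth radial function $\eta\ge0$ supported in the unit ball, and set $Z_i=\eta(\cdot-Q_i)\n w_i$. Then $\int Z_i\otimes\n w_i=\gamma_0\,\mathrm{Id}$, with $\gamma_0>0$.

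\begin{pro}\label{red}
There are $\sigma>0$ and numbers $\gamma_\e>0$ such that the following holds for small $\e$. For every admissible configuration there are a function $u$ and vectors $\F_i\in\R^N$, depending continuously on the configuration, such that
\begin{equation}\label{proj}
-\Delta u+u-u_+^p=-\gamma_\e\sum_i\F_i\cdot Z_i\quad\text{in }\Om_\e,\qquad\pa_\nu u=0\quad\text{on }\pa\Om_\e,
\end{equation}
\begin{equation}\label{close}
|u-w_i|\le e^{-L/3}\quad\text{in }\Om_i .
\end{equation}
If $Q_i$ is not a foot, then
\begin{equation}\label{F1}
\F_i=\sum_{j\ne i}\Theta(Q_i-Q_j)+O(e^{-(1+\sigma)L}).
\end{equation}
If $Q_i$ is a foot, then
\begin{equation}\label{F2}
\F_i=\sum_{j\ne i}\Theta(Q_i-Q_j)+\Psi(2d_i)\n d(\e Q_i)+O(\e L^{N+1}\Psi(L)).
\end{equation}
The errors are uniform with respect to the configuration.
\end{pro}

If all the $\F_i$ vanish, then $u>0$ by the maximum principle, and $u$ solves \eqref{tP}.

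\subsection{Proof of Proposition \ref{red}}

\noindent$\bullet$ {\bf Step 1: Boundary corrections.}
Let $\Delta h=h$ in $\Om_\e$, and write $d_\e(x)=\mathrm{dist}(x,\pa\Om_\e)$. We claim that
\begin{equation}\label{bd}
|h(x)|\le CL^{\frac{N-1}2}e^{-\min\{d_\e(x),2L\}}\|\pa_\nu h\|_{L^\infty(\pa\Om_\e)},
\end{equation}
and that the same bound holds for $\n h$ where $d_\e\ge2$.

Take a smooth $\tilde d\ge0$ on $\overline\Om$, equal to $d$ near $\pa\Om$, with $|\n\tilde d|\le1$. For small $\e$ the function $B=\exp(-\tilde d(\e x)/2\e)$ satisfies $\Delta B\le B$ and $\pa_\nu B=-\frac12$. By comparison, $\|h\|_\infty\le2\|\pa_\nu h\|_\infty$. The mean value property and interior gradient estimates then give the claim.

Let $\varphi_j$ solve $\Delta\varphi_j=\varphi_j$ with $\pa_\nu\varphi_j=-\pa_\nu w_j$. Then $\|\pa_\nu\varphi_j\|_\infty\le Ce^{-d_j}$. By \eqref{bd},
\begin{equation}\label{phi1}
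|\n\varphi_j(Q_i)|\le e^{-\frac32L+o(L)}\qquad\text{unless both $Q_i$ and $Q_j$ are feet.}
\end{equation}
For a foot $Q_j$, let $\bar Q_j$ be the nearest boundary point and let $Q_j^*=2\bar Q_j-Q_j$. The point $Q_j^*$ is at distance $d_j$ from $\Om_\e$. The function $g(\cdot-Q_j)+g(\cdot-Q_j^*)$ has zero normal derivative on the tangent plane at $\bar Q_j$. In $B_{3L}(\bar Q_j)$, the boundary is within $C\e L^2$ of this plane, and its normal varies by at most $C\e L$. Outside this ball both terms and their gradients are $O(e^{-2L})$. Together with \eqref{wg}, this gives
\[
\|\pa_\nu(\varphi_j-g(\cdot-Q_j^*))\|_\infty\le C\e L^2e^{-L/2}.
\]
Hence, by \eqref{bd}, for two feet (possibly equal) we have
\begin{equation}\label{phi2}
-\n\varphi_j(Q_i)=\Theta(Q_i-Q_j^*)+O(\e L^{N+1}\Psi(L)).
\end{equation}

\noindent$\bullet$ {\bf Step 2: The approximate solution.}
Let $U=\sum_j(w_j+\varphi_j)$. It solves $-\Delta U+U=\sum w_j^p$ with Neumann conditions, so $U>0$. For $x\in\Om_i$ and $r=|x-Q_i|$, admissibility and \eqref{bd} give
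\begin{equation}\label{R}
R_i:=\sum_{j\ne i}w_j+\sum_j|\varphi_j|\le e^{-\max\{L/2,\,L-r\}+o(L)} .
\end{equation}
Set $\bar p=\min\{p,2\}$ and $\mathcal E=U^p-\sum w_j^p$. In $\Om_i$ we have $|\mathcal E|\le C(w_i^{p-1}R_i+R_i^p)$. Hence $\|\mathcal E\|_\infty\le e^{-\bar pL/2+o(L)}$.

\medskip\noindent$\bullet$ {\bf Step 3: The projected problem.}
Given $h\in L^\infty(\Om_\e)$, consider the problem for $\phi$ and $c_i\in\R^N$
\begin{equation}\label{lin}
-\Delta\phi+\phi-pU^{p-1}\phi=h+\sum c_i\cdot Z_i,\qquad\pa_\nu\phi=0,\qquad\int\phi Z_i=0\ \text{ for all }i .
\end{equation}
We claim that $\|\phi\|_\infty+\max|c_i|\le C\|h\|_\infty$. Let $\varrho=\frac12(L-L^{2/3})$, so that $B_\varrho(Q_i)\subseteq\Om_i$. Let $\chi_i$ be the translate to $Q_i$ of a radial cutoff $0\le\chi\le1$, equal to $1$ on $B_{\varrho-1}$, supported in $B_\varrho$, and bounded in $C^2$ uniformly in $\e$. Testing \eqref{lin} with $\chi_i\n w_i$ and using \eqref{R}, we find
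\[
|c_i|\le C\|h\|_\infty+o(1)\|\phi\|_\infty .
\]
If the claim fails, there is a sequence with $\e\to0$, $\|\phi\|_\infty=1$ and $\|h\|_\infty+\max|c_i|\to0$. The maximum principle for $1-\Delta$ gives $1\le\|pU^{p-1}\phi\|_\infty+o(1)$. By \eqref{R}, $|\phi|\ge c$ at some point at bounded distance from some $Q_i$. Translating by $Q_i$ and passing to the limit, we obtain a non-zero bounded solution of the linearization of \eqref{w} which is orthogonal to $\eta\n w$. This is impossible, and the claim follows. By the Fredholm alternative, \eqref{lin} is uniquely solvable.

We now solve \eqref{lin} with
\[
h=\mathcal E+(U+\phi)_+^p-U^p-pU^{p-1}\phi .
\]
On the ball $\|\phi\|_\infty\le e^{-L/2}$, this expression has Lipschitz constant $o(1)$ in $\phi$. The contraction principle gives a unique solution in the ball, and it satisfies $\|\phi\|_\infty\le e^{-\bar pL/2+o(L)}$. By uniqueness and elliptic estimates, $\phi$ and the $c_i$ depend continuously on the configuration. The function $u=U+\phi$ satisfies \eqref{close} and $-\Delta u+u-u_+^p=\sum c_i\cdot Z_i$.

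\medskip\noindent$\bullet$ {\bf Step 4: The multipliers.}
In $B_\varrho(Q_i)$ we have
\[
(-\Delta+1-pw_i^{p-1})\phi=c_i\cdot Z_i+pw_i^{p-1}(U-w_i)+\mathcal N_i-\sum_{j\ne i}w_j^p,
\]
where $\mathcal N_i=u_+^p-w_i^p-pw_i^{p-1}(u-w_i)$ satisfies $|\mathcal N_i|\le Cw_i^{\bar p-2}(R_i^2+\phi^2)$. We test this equation with $\chi_i\n w_i$. Up to factors $e^{o(L)}$:
\begin{itemize}
\item the left-hand side contributes at most $e^{-L/2}\|\phi\|_\infty$;
\item $\mathcal N_i$ contributes at most $\|\phi\|_\infty^2+\max_{r\le L/2}e^{-(\bar p-1)r-2(L-r)}$;
\item the last sum contributes at most $\max_{r\le L/2}e^{-r-p(L-r)}$.
\end{itemize}
By \eqref{wg}, replacing $U-w_i$ with
\[
h_i=\sum_{j\ne i}g(\cdot-Q_j)+\sum_j\varphi_j
\]
produces a further error $e^{-pL+o(L)}$. All these errors are at most $e^{-(1+\bar p)L/2+o(L)}$.

Write $\chi\n(w^p)=\n W$, with $W\ge0$ radial and supported in $B_\varrho$. Since $\Delta h_i=h_i$ in $B_\varrho(Q_i)$, an integration by parts and the mean value property give
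\[
\gamma_0c_i=\Big(\int W\mathcal I\Big)\n h_i(Q_i)+O\big(e^{-(1+\bar p)L/2+o(L)}\big).
\]
Moreover $\int W\mathcal I\to\int w^p\mathcal I>0$. Set $\gamma_\e=\gamma_0^{-1}\int W\mathcal I$ and $\F_i=-c_i/\gamma_\e$. Then \eqref{F1} and \eqref{F2} follow from \eqref{phi1} and \eqref{phi2}, with $\sigma=(\bar p-1)/4$. Here we use that $\Theta(Q_i-Q_i^*)=\Psi(2d_i)\n d(\e Q_i)$, and that $|Q_i-Q_j^*|\ge2L$ for different feet. \qed

\section{Solution of the reduced problem}\label{s:bal}

We now place chains of spikes along a net and inside its boxes, and we adjust them so that all the forces vanish. In this section the constants may depend on the net and on the boxes.

\begin{pro}\label{bal}
Let $\G$ and $\Phi_1,\dots,\Phi_M$ be as in Proposition \ref{net}. There are constants $b_\beta>0$ with the following property. Let $\kappa\in(0,1)$, and let $m_\beta=m_\beta(\e)$ be integers such that $m_\beta\to\infty$ and $m_\beta\le\e^{-\kappa}$. Then for every small $\e$ there is an admissible configuration with $\F_i=0$ for all $i$. The points $\e Q_i$ are divided into sets $\mathcal P_0,\dots,\mathcal P_M$ such that, as $\e\to0$:
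\begin{itemize}
\item[(a)] $\mathcal P_0\to|\G|$ in the Hausdorff distance, and $\#\mathcal P_0=O(\frac1{\e L})$;
\item[(b)] for $\beta\ge1$, the set $\mathcal P_\beta$ lies within $o(1)$ of the image of $\Phi_\beta$, and $\#\mathcal P_\beta=(b_\beta+o(1))\dfrac{m_\beta^{N-1}}{\e L}$.
\end{itemize}
\end{pro}

\subsection{Construction of the chains}

The edges of $\G$ will be called segments of {\em level} $1$. For each box, choose $m_\beta$ equally spaced points in its interval $I$, including the endpoints. The segments of level $j\in\{2,\dots,N\}$ are
\[
\Phi_\beta\big(\{t_1\}\times\dots\times\{t_{j-1}\}\times[0,1]\times\{c_{j+1}\}\times\dots\times\{c_N\}\big),
\]
where each $t_l$ is one of the chosen points and $c_l\in\{0,1\}$. By Definition \ref{box}, they have the following properties.
\begin{itemize}
\item Their lengths $\ell_e$ are bounded above and below by positive constants.
\item Each end of a segment of level $j\ge2$ lies on a segment of level $j-1$, at distance at least $c$ from the ends of the latter. The two segments meet at an angle in $[80^\circ,100^\circ]$.
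\item There are no intersections other than these and the vertices of $\G$. Disjoint segments are at distance at least $c\e^\kappa$.
\end{itemize}

We prescribe the force $F_e=f_e\Psi(L)$ on the segments of level $1$, and $F_e=\e^{10(j-1)}\Psi(L)$ on those of level $j\ge2$. The chain along $e$ will have $n_e$ links, and nominal spacing
\[
s_e=\frac{\ell_e}{\e(n_e+\frac12)}\quad\text{if $e$ is a leg},\qquad s_e=\frac{\ell_e}{\e n_e}\quad\text{otherwise}.
\]
When $s_e$ is comparable to $L$, changing $n_e$ by one changes $s_e$ by $O(\e L^2)$. So for every small $\e$ we can choose $n_e$ such that
\begin{equation}\label{tune}
\Psi(s_e)=F_e\,(1+O(\e L^2)).
\end{equation}
Then $s_e=L+O(1)$ at level $1$, and $s_e=L+O(\sqrt L)$ at the other levels. All the $n_e$ are comparable to $\frac1{\e L}$.

The configuration depends on three groups of unknowns:
\begin{itemize}
\item $X\in\kg^\perp\subseteq(\R^N)^V$, with $|X|\le\e L^{N+3}$;
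\item for each leg $e=[a,\pi(a)]$, a vector $t_e\perp\n d(a)$ and a number $r_e$, with $|t_e|+|r_e|\le\e L^{N+2}$;
\item for each segment $e$ and $0<i<n_e$, a vector $z_{e,i}\in\R^N$, with $|z_{e,i}|\le\e^5$.
\end{itemize}
They range in a compact convex set $\mathcal B$. We also set $z_{e,0}=z_{e,n_e}=0$.

For each vertex $a$ we put a spike at $Q_a=(a+X_a)/\e$. For an edge $e$ of $\G$, let $\ell_e(X)$ be its length after the displacement $X$, and let $s_e(X)=s_e\ell_e(X)/\ell_e$. For a leg $e$ at $a$ we put a foot at
\[
\frac1\e\,\pi(a+X_a+t_e)+\Big(\frac{s_e(X)}2+r_e\Big)\nu_e,\qquad\text{where }\nu_e=\n d(a+X_a+t_e).
\]
By induction on the level, we define the chain along a segment $e$ by
\[
Q_{e,i}=Q_{e,0}+iq_e+z_{e,i}\quad(0\le i\le n_e),\qquad q_e=\frac{Q_{e,n_e}-Q_{e,0}}{n_e}.
\]
Its end spikes are chosen as follows. For a bar they are the two vertex spikes. For a leg at $a$, the spike $Q_{e,0}$ is the foot and $Q_{e,n_e}=Q_a$. If $e$ has level $j\ge2$ and one of its ends lies on a segment $e'$ of level $j-1$, at the affine parameter $t\in(0,1)$, the end spike is $Q_{e',\lfloor tn_{e'}\rfloor}$. This index does not depend on the unknowns.

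By induction, the end spikes of every chain are within $CL^{N+3}$ of the ends of $\frac1\e e$. Therefore, uniformly in $\mathcal B$,
\begin{equation}\label{q}
|q_e|=s_e+O(\e L^{N+4}),
\end{equation}
and the direction of $q_e$ differs from that of $e$ by $o(1)$. Since $\e^{\kappa-1}\gg L^{N+3}$, chains along disjoint segments are at distance much larger than $L$.

Two vectors forming an angle $\vartheta$ differ by at least $2\sin\frac\vartheta2$ times the smaller of their lengths. All our angles are larger than a fixed $\vartheta>60^\circ$. Hence, after decreasing $\sigma$, any two spikes which are not consecutive in a chain are at distance at least $(1+2\sigma)L$. Their total contribution to \eqref{F1} and \eqref{F2} is $O(e^{-(1+\sigma)L})$, which is smaller than $\Psi(L)$ times any power of $\e$.

Along a leg, the distance from $\pa\Om_\e$ starts at $\frac L2+O(1)$ and increases by $(1+o(1))L$ at each link. The other segments stay in a fixed compact subset of $\Om$. So the configuration is admissible, for a suitable $C_0$.

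\subsection{Proof of Proposition \ref{bal}}

We write the force on each spike as an invertible linear expression in the unknowns, plus an error which is uniform in $\mathcal B$.

\medskip\noindent$\bullet$ {\bf Step 1: Inner spikes of a chain.}
Let $0<i<n_e$. At most one chain of the next level ends at $Q_{e,i}$, and it exerts a force $O(\e^{10}F_e)$. By \eqref{F1}, \eqref{tune} and \eqref{q},
\begin{align*}
\F_{e,i}&=\Theta(q_e+z_{e,i}-z_{e,i-1})-\Theta(q_e+z_{e,i+1}-z_{e,i})+O(\e^{10}F_e)\\
&=D\Theta(q_e)\,(2z_{e,i}-z_{e,i-1}-z_{e,i+1})+O(\e^{10}F_e).
\end{align*}
The symmetric matrix $D\Theta(q)$ has eigenvalues $\Psi'(|q|)$ and $\Psi(|q|)/|q|$. Hence $|D\Theta(q_e)^{-1}|\le CL/F_e$. The second difference operator with zero boundary values has an inverse of norm at most $n_e^2$ in the maximum norm. So the equations $\F_{e,i}=0$ are equivalent to
\begin{equation}\label{fix1}
z=T_1,\qquad\text{where }\|T_1\|_\infty\le C\e^8 .
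\end{equation}
Here and below, $T_1,T_2,T_3$ are continuous functions on $\mathcal B$.

\medskip\noindent$\bullet$ {\bf Step 2: Feet.}
Let $e$ be a leg at $a$. Since $t_e\perp\n d(a)$, we have $d(a+X_a+t_e)=\ell_e(X)+O(\e^2L^C)$ and $t_e\cdot\nu_e=O(\e^2L^C)$. The identity $x=\pi(x)+d(x)\n d(x)$, at $x=a+X_a+t_e$, gives
\[
Q_a-Q_{e,0}=n_es_e(X)\nu_e-\frac{t_e}\e+O(\e L^C).
\]
Since $\e n_es_e(X)=d(a)+O(\e L^C)$, it follows that $q_e=s_e(X)\big(\nu_e-t_e/d(a)\big)+O(\e^2L^C)$. Therefore
\begin{equation}\label{leg}
\Theta(q_e)=\Psi(s_e(X))\Big(\nu_e-\frac{t_e}{d(a)}+O(\e^2L^C)\Big).
\end{equation}
By \eqref{F2}, the force on the foot is
\begin{align*}
\F_{e,0}&=-\Theta(q_e+z_{e,1})+\Psi(s_e(X)+2r_e)\,\nu_e+O(\e L^{N+1}\Psi(L))\\
&=\Psi(s_e)\frac{t_e}{d(a)}+2\Psi'(s_e)\,r_e\n d(a)+O(\e L^{N+1}\Psi(L)).
\end{align*}
So the equations $\F_{e,0}=0$ are equivalent to
\begin{equation}\label{fix2}
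(t_e,r_e)_e=T_2,\qquad\text{where }|T_2|\le C\e L^{N+1}.
\end{equation}

\noindent$\bullet$ {\bf Step 3: Vertices.}
Let $\F_V\in(\R^N)^V$ collect the forces on the vertex spikes. By \eqref{F1} and \eqref{leg},
\[
\F_V=\sum_{e\in\G}\Psi(s_e(X))\,\n\ell_e(X)+O(\e L^{N+2}\Psi(L)).
\]
We expand in $X$, using \eqref{tune} and $\sum f_e\n\ell_e=0$. This gives
\[
\frac{\F_V}{\Psi(L)}=A_\e X+O(\e L^{N+2}),\qquad A_\e=H-\sum_{e\in\G}\Lambda_e\,\n\ell_e\otimes\n\ell_e,
\]
where $\Lambda_e=-s_e\Psi'(s_e)/(\ell_e\Psi(L))$ is comparable to $L$.

The symmetric matrix $A_\e$ vanishes on $\kg$. We claim that it has a uniformly bounded inverse on $\kg^\perp$. Otherwise, along a sequence $\e\to0$, there are unit vectors $X_\e\to X_0$ in $\kg^\perp$ with $A_\e X_\e\to0$. Multiplying by $X_\e$, we see that $\sum\Lambda_e(\n\ell_e\cdot X_\e)^2$ is bounded. Hence $X_0$ is a flex. Multiplying by $X_0$, we then get $HX_0\cdot X_0=0$, which contradicts non-degeneracy. So the condition $\F_V\in\kg$ is equivalent to
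\begin{equation}\label{fix3}
X=T_3,\qquad\text{where }T_3\in\kg^\perp,\quad|T_3|\le C\e L^{N+2}.
\end{equation}

\noindent$\bullet$ {\bf Step 4: Conclusion.}
By \eqref{fix1}, \eqref{fix2} and \eqref{fix3}, for small $\e$ the functions $T_1,T_2,T_3$ define a continuous map of $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point. At this point all the forces vanish except possibly those on the vertex spikes, and $\F_V=Y|_V$ for some $Y\in\kg$.

Multiply \eqref{proj} by $Y(\e x)\cdot\n u$ and integrate. The left-hand side gives zero, because $Y(\e x)$ generates isometries of $\Om_\e$. On the right-hand side we integrate by parts and use \eqref{close}. We obtain
\[
0=\sum_{a\in V}\int\big(Y(a)\cdot Z_a\big)\big(Y(\e x)\cdot\n u\big)=\gamma_0\sum_{a\in V}|Y(a)|^2+o(1)|Y|^2 .
\]
Hence $Y=0$, and all the forces vanish.

Let $\mathcal P_0$ consist of the spikes of level $1$, and $\mathcal P_\beta$ of the remaining spikes of the box $\Phi_\beta$, all multiplied by $\e$. Each chain has $(1+o(1))\frac{\ell_e}{\e L}$ spikes. The box contains $m_\beta^{N-1}$ chains of level $N$, and $O(m_\beta^{N-2})$ chains of lower level. So (a) and (b) hold, with $b_\beta$ equal to the mean value of $|\pa_N\Phi_\beta|$ over $I^{N-1}$. \qed

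\section{Proofs of the main results}\label{s:app}

We first record a consequence of \eqref{P}. Testing with $u$ gives $\int(\e^2|\n u|^2+u^2)=\int u^{p+1}$. Testing with $\zeta u$, for a fixed $\zeta\in C^1(\overline\Om)$, then gives
\begin{equation}\label{test}
\int_\Om\zeta\,(\e^2|\n u|^2+u^2)=\int_\Om\zeta\,u^{p+1}+O(\e)\int_\Om u^{p+1}.
\end{equation}

\subsection{Proof of Theorem \ref{main}}

Let $S$ be given by Proposition \ref{net}. By \eqref{test}, it is enough to prove the first limit in (i). We compare measures in the norm $\|\cdot\|_*$ dual to the Lipschitz functions on $\overline\Om$, which metrizes the weak convergence of positive measures.

Fix $\delta>0$. Choose points $x_1,\dots,x_M\in K$ and masses $\mu_\beta>0$, with $\sum\mu_\beta=\mu(K)$, such that the corresponding atomic measure is within $\delta$ of $\mu$. Let $\G$ and $\Phi_\beta$ be given by Proposition \ref{net}. Set $\alpha=\int_{\R^N}w^{p+1}$ and
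\[
m_\beta=\Big\lfloor\Big(\frac{\mu_\beta\,\e^{1-k}L}{\alpha\,b_\beta}\Big)^{\frac1{N-1}}\Big\rfloor .
\]
Since $k\ge1$, we have $m_\beta\to\infty$. Since $k<N$, we can fix $\kappa\in(\frac{k-1}{N-1},1)$, and then $m_\beta\le\e^{-\kappa}$ for small $\e$. Proposition \ref{bal} gives, for every small $\e$, a solution $u_{\e,\delta}(x)=u(x/\e)$ of \eqref{P} with
\[
\e^k\,\#\mathcal P_0\to0,\qquad\alpha\,\e^k\,\#\mathcal P_\beta\to\mu_\beta .
\]
By \eqref{close}, and because $\Om_i\supseteq B_\varrho(Q_i)$, for every $\zeta\in C(\overline\Om)$ we have
\[
\e^{k-N}\int_\Om\zeta\,u_{\e,\delta}^{p+1}=\alpha\,\e^k\sum_i\zeta(\e Q_i)+o(1).
\]
Hence there is $\e(\delta)>0$ such that, for all $\e<\e(\delta)$,
\[
\|\e^{k-N}u_{\e,\delta}^{p+1}dx-\mu\|_*\le2(1+\mu(K))\,\delta,\qquad\mathrm{dist}_{\mathcal H}(\{\e Q_i\},S)\le2\delta .
\]

Choose a sequence $\e_l$ decreasing to zero, with $\e_l<\e(1/l)$. Set $u_\e=u_{\e,1/l}$ for $\e_{l+1}<\e\le\e_l$. This family is defined for all small $\e$ and satisfies (i). Its points $\e Q_i$ converge to $S$, and \eqref{close} holds for each of its members. Since $w$ decays at infinity and $w(0)>1$, (ii) follows. \qed

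\subsection{Proof of Proposition \ref{sharp}}

(a) We may assume $N\ge3$. Let $E_\e=\int u_\e^{p+1}$, and take $\zeta\in C_c^\infty(\Om)$ equal to $1$ near the support of the limit measure. By \eqref{test}, the integrals of $\e^2|\n u_\e|^2$, $u_\e^2$ and $u_\e^{p+1}$ over $\{\zeta\ne1\}$ are $o(E_\e)$. Testing \eqref{P} with $\zeta\,x\cdot\n u_\e$, we therefore obtain
\[
\Big(\frac{N-2}2-\frac N{p+1}\Big)E_\e+\int_\Om u_\e^2=o(E_\e).
\]
This excludes $p>p^*$. If $u_\e$ is uniformly bounded, then $\int u_\e^2\ge cE_\e$, and $p=p^*$ is excluded too.

\medskip
(b) We use the moving planes method of \cite{gnn}, allowing an exponentially small error. Assume $x_0=0$ and $\theta<\frac18$. Set $u(x)=u_\e(\e x)$, $r=\theta R/\e$ and $\omega=e^{-R/(8\e)}$.

Outside $B_r$ the function $u$ tends to zero uniformly, so $\Delta u\ge\frac12u$ there. By comparison on balls of radius $\frac R{4\e}$, both $u$ and $\n u$ are $o(\omega)$ within distance $1$ of the sphere $|x|=\frac R{2\e}$. Cutting off near this sphere, we obtain a compactly supported function $\tilde u\ge0$ such that $|-\Delta\tilde u+\tilde u-\tilde u^p|\le\omega$ in $\R^N$.

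For $|\lambda|\le r$, let $x^\lambda$ be the reflection of $x$ across $\{x_1=\lambda\}$. On $\{x_1>\lambda\}$ set $v_\lambda(x)=\tilde u(x^\lambda)-\tilde u(x)$. Then
\[
|-\Delta v_\lambda+v_\lambda-c_\lambda v_\lambda|\le2\omega,\qquad0\le c_\lambda\le pM^{p-1},
\]
and $c_\lambda\le\frac12$ at the points outside $B_r$ where $v_\lambda<0$. Fix $s>0$ with $pM^{p-1}s\le\frac12$. We claim that
\begin{equation}\label{mp}
v_\lambda\ge0\ \text{ in }B_r\cap\{x_1\ge\lambda+s\}\qquad\Longrightarrow\qquad\inf v_\lambda\ge-8\omega .
\end{equation}
Indeed, in this case the negative part satisfies weakly
\[
(-\Delta+\tfrac12)v_\lambda^-\le pM^{p-1}\mathbf 1_{\{\lambda<x_1<\lambda+s\}}\,v_\lambda^-+2\omega .
\]
Comparison with a function of $x_1$ alone gives $\|v_\lambda^-\|_\infty\le\frac12\|v_\lambda^-\|_\infty+4\omega$, which proves \eqref{mp}.

The hypothesis of \eqref{mp} is empty for $\lambda=r$. On the other hand $\inf v_{-r}\le-\frac12$, since $\max u\ge1$. By continuity, there is $\lambda$ with $\inf v_\lambda=-9\omega$. By \eqref{mp}, $v_\lambda$ is negative at some point of $B_r\cap\{x_1\ge\lambda+s\}$. Starting from this point, apply the Harnack inequality to $v_\lambda+9\omega\ge0$ along chains of $O(r)$ balls. For every fixed $s'>0$ we get
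\[
|v_\lambda|\le C_{s'}e^{Cr}\omega\qquad\text{in }B_{3r}\cap\{x_1\ge\lambda+s'\},
\]
with $C=C(N,p,M)$. The right-hand side tends to zero if $C\theta<\frac18$. Moreover $\n v_\lambda$ is bounded, $v_\lambda$ vanishes on $\{x_1=\lambda\}$, and $v_\lambda\to0$ uniformly outside $B_{3r}$. Hence $\|v_\lambda\|_\infty\to0$.

Along a subsequence, $\e\lambda$ converges to some $\lambda_0$. Each point of $S$ is a limit of points where $u_\e\ge1$. At the reflected points $u_\e\ge\frac12$, so their limit belongs to $S$ as well. Thus $S$ is symmetric with respect to $\{x_1=\lambda_0\}$. The same argument applies in every direction. All these hyperplanes pass through the center of the smallest ball containing $S$, so $S$ is invariant under the rotations about that point. \qed

\end{document}
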